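\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumerate}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\linspan}{span}

\begin{document}

\title[Hyperplane equipartitions and embeddings of projective spaces]{Hyperplane equipartitions, embeddings of projective spaces, and a converse to the test map scheme}
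\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gr\"unbaum--Hadwiger--Ramos problem asks in which dimensions any $j$ masses can be cut into $2^k$ equal parts by $k$ hyperplanes. We show that for two hyperplanes it is equivalent to the embedding problem for real projective spaces: for $d>j\ge 31$, any $j$ masses in $\R^d$ can be equipartitioned by two hyperplanes if and only if $\RP^{d-j}$ does not embed in $\R^{j-1}$. For every $k$ we prove a converse to the configuration space -- test map scheme. In large dimensions near the bound of Ramos, an equipartition theorem holds if and only if a Borsuk--Ulam-type theorem on a Stiefel manifold does. The proof shows that equivariant maps without zeros can be replaced by test maps of measures. It also shows that, for large $d$, the number of masses in $\R^d$ that two hyperplanes can always bisect is exactly the embedding dimension of $\RP^d$.
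\end{abstract}

\maketitle

\section{Introduction}

The ham sandwich theorem is the model for a large family of mass partition results, and most of them are proved in the same way. The candidate partitions form a configuration space, the masses define an equivariant test map on it, and a theorem of Borsuk--Ulam type shows that every such map has a zero. Stiefel manifolds are particularly effective configuration spaces \cite{CCFH}. For instance, Sadovek and Sober\'on \cite{SS} deduce the complex central transversal theorem from a Borsuk--Ulam-type theorem for complex Stiefel manifolds.

This scheme works in one direction only. If an equivariant map without zeros exists, nothing follows about masses, because test maps form a very thin subset of all equivariant maps. For Tverberg-type problems, a converse was found by Mabillard and Wagner \cite{MW}, and it led to the counterexamples to the topological Tverberg conjecture. Our aim is to prove a converse for partitions by hyperplanes and to draw exact answers from it.

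A \emph{mass} in $\R^d$ is a nonzero finite Borel measure that vanishes on every hyperplane. We say that $k$ hyperplanes \emph{equipartition} a mass if the $2^k$ orthants they define have equal measure. Let $\Delta(j,k)$ be the least $d$ such that any $j$ masses in $\R^d$ have a common equipartition by $k$ hyperplanes. The ham sandwich theorem says that $\Delta(j,1)=j$. The problem of finding $\Delta(j,k)$ goes back to Gr\"unbaum \cite{Gru} and Hadwiger \cite{Had}; see \cite{BFHZ18} for its history. Masses on the moment curve give $k\Delta(j,k)\ge(2^k-1)j$ \cite{Avi,Ram}, which suggested the following.

\begin{conjecture}[Ramos 1996]
For all $j,k\ge1$ we have $\Delta(j,k)=\lceil (2^k-1)j/k\rceil$.
\end{conjecture}

For $k=2$ the conjecture holds when $j$ is within one of a power of two, by work of Mani-Levitska, Vre\'cica and \v{Z}ivaljevi\'c \cite{MVZ} and of Blagojevi\'c, Frick, Haase and Ziegler \cite{BFHZ16,BFHZ18}. It was recently disproved by Sober\'on \cite{Sob}, who showed that $\Delta(1,4)=5$ by perturbing a Gaussian. Frick \cite{Fri} then disproved it for $k=2$ and every $j\equiv2\pmod 4$ with $j\ge6$, using Gaussians whose covariances give a bilinear obstruction. Both constructions rest on explicit tensors, and they leave open what the true value of $\Delta(j,k)$ is.

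Our first result gives the answer for two hyperplanes. Let $\emb(m)$ be the least $N$ such that $\RP^m$ embeds smoothly in $\R^N$. Let $\ell(m)$ be the least $N$ for which there is a continuous map
\[
a\colon\{(x,y)\in\RP^m\times\RP^m: x\ne y\}\longrightarrow S^{N-1}\quad\text{with}\quad a(y,x)=-a(x,y).
\]
It is known that $\ell(m)=\emb(m)$ for all $m\ge16$ \cite{Hae,GL}.

\begin{restatable}[Equipartitions by two hyperplanes]{theorem}{thmTwo}\label{thm:two}
For every $j\ge6$,
\[
\Delta(j,2)=j+\min\{m:\ell(m)\ge j\}.
\]
In particular, for $d>j\ge31$, any $j$ masses in $\R^d$ can be equipartitioned by two hyperplanes if and only if $\RP^{d-j}$ does not embed smoothly in $\R^{j-1}$.
\end{restatable}

The values for $j\le5$ are among the known cases above. The formula can be inverted: $\emb(m)=\max\{j:\Delta(j,2)\le j+m\}$ for $m\ge16$. So the two-hyperplane problem is equivalent to the embedding problem for real projective spaces, and every embedding or non-embedding theorem becomes a theorem on masses. The counterexamples of Frick occur at the parameters of the classical embeddings $\RP^m\subseteq\R^{2m-1}$ for odd $m\ge3$. Better embeddings give the following.

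\begin{corollary}\label{cor:values}
We have $\Delta(j,2)=j+8$ for $11\le j\le16$, and $\Delta(j,2)=j+16$ for $24\le j\le32$. The difference $\Delta(j,2)-3j/2$ is unbounded.
\end{corollary}

For example, $\Delta(24,2)=40$, where the conjectured value was $36$.

We now turn to an arbitrary number $k\ge2$ of hyperplanes. The group $\Gamma=\Z_2^k\rtimes\mathfrak S_k$ acts by signed permutations on the space $(S^d)^k$ of $k$-tuples of oriented hyperplanes, and on the Stiefel manifold $V_k(\R^n)$ of orthonormal $k$-frames. Let $U$ be the vector space with one coordinate for each nonempty $I\subseteq[k]$, with the linear $\Gamma$-action that makes $(s_1,\dots,s_k)\mapsto(\prod_{i\in I}s_i)_I$ equivariant. For $A\subseteq[k]$, let $U_A\subseteq U$ consist of the coordinates with $|I|\in A$, and put $U_{\ge3}=U_{\{3,\dots,k\}}$. The test map of $j$ masses is a $\Gamma$-map $(S^d)^k\to U^{\oplus j}$. It is \emph{normalized}: in the first summand, the coordinate $\{a,b\}$ is positive whenever the oriented hyperplanes $a$ and $b$ coincide.

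\begin{restatable}[Converse to the test map scheme]{theorem}{thmConverse}\label{thm:converse}
For every $k\ge2$ there is a constant $C_k$ with the following property. Let $c=kd-(2^k-1)j\ge0$ and assume that $d\ge C_k(c+1)^2$. Then the following are equivalent.
\begin{enumerate}[(i)]
\item Any $j$ masses in $\R^d$ can be equipartitioned by $k$ hyperplanes.
\item Every normalized $\Gamma$-map $(S^d)^k\to U^{\oplus j}$ has a zero.
\item Every $\Gamma$-map $V_k(\R^d)\to U_{\ge3}\oplus U^{\oplus(j-1)}$ has a zero.
\end{enumerate}
\end{restatable}

Statement (ii) is the sufficient condition of the relative product scheme in \cite[Sec.~2]{BFHZ16}, and the theorem says that it is also necessary. For large $j$, the range covers the dimension predicted by Ramos and on the order of $\sqrt j$ further dimensions. In this range, statement (iii) is decided by a single normal bordism class (see Section~\ref{sec:sections}). We do not evaluate this class for $k\ge3$.

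The main ingredient is a realization theorem. For $\varphi\in L^1(\R^n)$, define a $\Gamma$-map $T_A\varphi\colon V_k(\R^n)\to U_A$ by
\[
T_A\varphi(u)=\Big(\int_{\R^n}\varphi(x)\prod_{i\in I}\sgn\langle u_i,x\rangle\,dx\Big)_{|I|\in A}.
\]

\begin{restatable}[Realization]{theorem}{thmReal}\label{thm:real}
For every $k\ge2$ there is a constant $C'_k$ with the following property. Let $A_0\subseteq A\subseteq[k]$ with $k\in A$, and let $\rho=\dim U_A$. Let $n,N,c\ge0$ be integers with $kn\le\rho N+c$ and $n\ge C'_k(c+1)^2$. If there is a $\Gamma$-map
\[
V_k(\R^n)\longrightarrow U_{A_0}\oplus U_A^{\oplus N}
\]
without zeros, then there is one of the form $(T_{A_0}\varphi_0,T_A\varphi_1,\dots,T_A\varphi_N)$, where $\varphi_0,\dots,\varphi_N$ are real Schwartz functions.
\end{restatable}

The difficulty is that a function of $n$ variables has to control a map of about $kn$ variables. Prescribing $T_A\varphi$ in one place changes it elsewhere and may create new zeros. We avoid this by a perturbation which, at each frame, involves only a few linear combinations of the $N$ functions. New zeros are then confined to a set of small dimension that is known in advance, and on that set $T_A\varphi$ can be prescribed freely.

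Theorem~\ref{thm:real} also applies to bisections. Two hyperplanes with affine equations $f=0$ and $g=0$ \emph{bisect} a mass if the sets $\{fg>0\}$ and $\{fg<0\}$ have equal measure. As usual, one of the hyperplanes may be at infinity. A conjecture of Langerman predicts that any $2d$ masses in $\R^d$ can be bisected in this way \cite{BPS}, and it is known that any $d+2^{\lfloor\log_2d\rfloor}$ can \cite{HK,BDKK}. We find the exact number.

\begin{restatable}[Bisections by two hyperplanes]{theorem}{thmBisect}\label{thm:bisect}
For all sufficiently large $d$, the largest $j$ such that any $j$ masses in $\R^d$ can be bisected by two hyperplanes is $\emb(d)$.
\end{restatable}

Section~\ref{sec:notation} fixes notation. In Sections~\ref{sec:k} and~\ref{sec:two} we prove the results on masses, assuming Theorem~\ref{thm:real} and two of the later lemmas. Theorem~\ref{thm:real} is proved in Section~\ref{sec:real}. The analytic lemmas are collected in Section~\ref{sec:walsh} and the topological ones in Section~\ref{sec:sections}.

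\section{Notation and conventions}\label{sec:notation}

\subsection*{Test maps}
A $\Gamma$-map is a continuous equivariant map. We write $U_A^{\oplus N}=U_A\otimes\R^N$, with trivial action on $\R^N$. The action on $V_k(\R^n)$ is free, so we may view $\Gamma$-maps on it as sections of vector bundles over the quotient.

A vector $v\in S^d$ defines the oriented hyperplane $\{x\in\R^d:\langle v,(1,x)\rangle=0\}$, which is at infinity for $v=(\pm1,0)$. For a finite signed measure $\mu$ that vanishes on hyperplanes, the \emph{Walsh coefficients} at $v\in(S^d)^k$ are
\[
\omega_I(\mu;v)=\int\prod_{i\in I}\sgn\langle v_i,(1,x)\rangle\,d\mu(x),\qquad\emptyset\ne I\subseteq[k].
\]
They are continuous in $v$, are bounded by the total variation of $\mu$, and form a $\Gamma$-map to $U$. If $\mu$ is a mass, they all vanish exactly when $v$ is an equipartition of $\mu$; in that case no hyperplane is at infinity. Also, $\omega_{\{a,b\}}(\mu;v)=\mu(\R^d)>0$ if $v_a=v_b$, so test maps are normalized.

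We identify a frame $u$ with the tuple of hyperplanes $u_i^\perp$, and an integrable function with the measure it defines. Thus the coordinates of $T_A\varphi(u)$ are the numbers $\omega_I(\varphi;u)$. We put $S_I(u)=\linspan\{u_i:i\in I\}$ and $S(u)=S_{[k]}(u)$. The standard Gaussian density is denoted by $\gamma$. A \emph{cone} is a subset of $\R^n\setminus\{0\}$ that is invariant under multiplication by nonzero scalars. For an open cone $O$, let $\cS(O)$ be the space of real Schwartz functions whose Fourier transform has compact support in $O$.

\subsection*{Genericity}
A property of the points of a vector space is \emph{generic} if it holds outside a set of measure zero. We use standard dimension counts for semialgebraic sets \cite{BCR}. A semialgebraic set of dimension $q$ has a coordinate projection to $\R^q$ whose image has nonempty interior. This gives the following fact.
\begin{itemize}
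\item[$(*)$] A nonempty semialgebraic set of codimension at most $q$ in a product of affine spaces projects, after omitting at most $q$ factors, onto a set with nonempty interior.
\end{itemize}

\subsection*{Projective spaces}
The functions $\ell$ and $\emb$ are nondecreasing, and $\ell(m)\le\emb(m)\le2m$. We need the following results, which can be found in Gonz\'alez and Landweber \cite[Secs.~1 and 3]{GL}:
\begin{equation}\label{eq:GL}
\ell(m)=\emb(m)\ \text{ for }m\ge16,\qquad\ell(2^s)=2^{s+1},\qquad\ell(7)\le10,\qquad\ell(15)\le23 .
\end{equation}
The last two bounds come from embeddings due to Rees. Davis \cite{Dav} proved that $\RP^{2(q+\alpha(q)-1)}$ does not immerse in $\R^{4q-2\alpha(q)}$, where $\alpha(q)$ is the number of ones in the binary expansion of $q$. Hence
\begin{equation}\label{eq:Davis}
\emb(m)\ge2m-O(\log m).
\end{equation}

For $k=2$ we write $L=U_{\{2\}}$, so that $U=U_{\{1\}}\oplus L$. Swapping the two vectors acts trivially on $L$, and negating one of them acts by $-1$. Following Berrick, Feder and Gitler \cite{BFG}, we have
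\begin{equation}\label{eq:BFG}
\ell(m)\le N\iff\text{there is a $\Gamma$-map $V_2(\R^{m+1})\to L^{\oplus N}$ without zeros.}
\end{equation}
Indeed, a map $a$ as in the definition of $\ell(m)$ gives the $\Gamma$-map $\Phi(x,y)=a([x+y],[x-y])$, which is defined on all linearly independent pairs of unit vectors. Conversely, given $\Phi$ and unit vectors $x\neq\pm y$, let $a([x],[y])$ be the direction of $\Phi\big(\frac{x+y}{|x+y|},\frac{x-y}{|x-y|}\big)$.

\section{Equipartitions by $k$ hyperplanes}\label{sec:k}

In this section we deduce Theorem~\ref{thm:converse} from Theorem~\ref{thm:real}. The passage from functions to masses uses the Gaussian perturbation argument of Sober\'on \cite{Sob}.

\begin{lemma}\label{lem:masses}
Let $k\ge2$ and $\varphi_0,\dots,\varphi_{j-1}\in L^1(\R^d)$. Assume that the map
\[
(T_{\{3,\dots,k\}}\varphi_0,\ T_{[k]}\varphi_1,\dots,T_{[k]}\varphi_{j-1})
\]
has no zero on $V_k(\R^d)$. Then there are $j$ masses in $\R^d$, with smooth positive densities, that have no common equipartition by $k$ hyperplanes.
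\end{lemma}

\begin{proof}
The hypothesis is open in the $L^1$ norm, so we may assume that the $\varphi_l$ are smooth and compactly supported. For small $\varepsilon>0$, the densities
\[
\mu_0=\gamma+\varepsilon\varphi_0,\qquad\mu_l=\mu_0+\varepsilon\varphi_l\quad(1\le l\le j-1)
\]
are positive. Suppose that they have a common equipartition $v^\varepsilon$ for a sequence $\varepsilon\to0$. Then, for all $I$ and all $l\ge1$,
\begin{equation}\label{eq:pert}
\omega_I(\varphi_l;v^\varepsilon)=0,\qquad\omega_I(\gamma;v^\varepsilon)=-\varepsilon\,\omega_I(\varphi_0;v^\varepsilon).
\end{equation}
A subsequence of the $v^\varepsilon$ converges to an equipartition of $\gamma$. Its hyperplanes pass through the origin and are pairwise orthogonal, so it is a frame $u$. By continuity, $T_{[k]}\varphi_l(u)=0$ for $l\ge1$.

Near $u$, the coefficients $\omega_I(\gamma;\cdot)$ are smooth functions of the vector $z$ formed by the $k$ offsets of the hyperplanes and the $\binom k2$ inner products of their unit normals. The coefficients with $|I|\le2$ have an invertible diagonal Jacobian at $z=0$. Hence $z=O(\varepsilon)$ at $v^\varepsilon$, by \eqref{eq:pert}. If $|I|\ge3$ and only one coordinate of $z$ is nonzero, then one of the signs in the product is independent of the others and has mean zero, so $\omega_I(\gamma;\cdot)=0$. Thus the gradient at $z=0$ vanishes, and $\omega_I(\gamma;v^\varepsilon)=O(\varepsilon^2)$. Now \eqref{eq:pert} gives $\omega_I(\varphi_0;u)=0$ for $|I|\ge3$, contrary to the hypothesis.
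\end{proof}

We can now prove the converse to the test map scheme, which we state again.

\thmConverse*

\begin{proof}
Test maps are normalized, so (ii) implies (i).

If (ii) fails, write $U^{\oplus j}=U_{\{1\}}\oplus U_{\{2\}}\oplus E''$ with $E''=U_{\ge3}\oplus U^{\oplus(j-1)}$, and apply Lemma~\ref{lem:stiefel} with $q=1$. Its hypotheses $d-k\ge c+1$ and $\dim E''\ge c+3$ hold when $C_k$ is large, and it shows that (iii) fails.

If (iii) fails, apply Theorem~\ref{thm:real} with $A=[k]$, $A_0=\{3,\dots,k\}$, $n=d$, $N=j-1$, and $c+2^k-1$ in place of $c$. Lemma~\ref{lem:masses} then shows that (i) fails.
\end{proof}

\section{Two hyperplanes and projective spaces}\label{sec:two}

Throughout this section $k=2$. To cover every $j\ge6$, we replace Theorem~\ref{thm:real} by a direct construction. The hyperplanes that halve all the masses will lie near a curved copy of $\RP^m$. The curvature lets us prescribe the remaining Walsh coefficient freely on pairs of such hyperplanes.

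\begin{lemma}\label{lem:curved}
Let $m\ge1$, $N\ge m+2$ and $d=m+1+N$. If $\ell(m)\le N$, then there are $N+1$ masses in $\R^d$ with no common equipartition by two hyperplanes.
\end{lemma}

\begin{proof}
Write $\R^d=\R^{m+1}\times\R^N$. Let $h\colon\R^{m+1}\to\R^N$ be a homogeneous polynomial map of degree $4m+1$. Define an odd continuous map
\[
g\colon S^{d-1}\longrightarrow\R^N,\qquad g(x,y)=y-|x|^{-4m}h(x),
\]
where $g(0,y)=y$. Let $M=g^{-1}(0)$, and let $\overline M\subseteq\RP^{d-1}$ be its image, which is a graph over $\RP^m$. Put
\[
Z=\{(u_1,u_2)\in V_2(\R^d):u_1,u_2\in M\}.
\]
An orbit in $Z$ is an unordered pair of orthogonal points of $\overline M$. We call it an \emph{edge}, and we consider the projective line that it spans.

We claim that, for generic $h$, the line of each edge meets the lines of the other edges in only finitely many points. Fix $q\le4m+2$ distinct points of $\RP^{d-1}$. By polynomial interpolation, requiring them to lie on $\overline M$ is either impossible or imposes $qN$ independent affine conditions on $h$. Define the \emph{surplus} of a semialgebraic family of $q$-point configurations as its dimension minus $qN$. For generic $h$, no member of a family with negative surplus lies on $\overline M$.

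One orthogonal pair has surplus $2(m+N)-1-2N=2m-1$. Fix such a pair, with line $\lambda$. We list how the surplus changes when points are added.
\begin{itemize}
\item Another orthogonal pair on $\lambda$ is disjoint from the first. It changes the surplus by $1-2N$, which makes it negative. So distinct edges have distinct lines.
\item Another point on $\lambda$ changes the surplus by $1-N<0$. So $\overline M\cap\lambda$ has at most $2m+1$ points.
\item Consider an orthogonal pair of points off $\lambda$ whose line meets $\lambda$. It is determined by one of its points and by the intersection with $\lambda$. If both points are new, the surplus changes by at most $m+N+1-2N\le-1$. If exactly one is new, it changes by at most $1-N\le-1$.
\end{itemize}
Suppose that the line $\lambda$ of an edge meets the other lines in infinitely many points. By the first two items, infinitely many edges with no endpoint on $\lambda$ have lines that meet $\lambda$. Choose $2m$ of them, each with an endpoint that was not used before. By the third item the resulting configuration has negative surplus. This proves the claim, and we fix such an $h$.

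For $(u_1,u_2)\in Z$, the projections of $u_1$ and $u_2$ to $\R^{m+1}$ are linearly independent, since $\overline M$ is a graph. So the map $\Phi$ described after \eqref{eq:BFG} gives a $\Gamma$-map $Z\to L^{\oplus N}$ without zeros. By the claim, Lemma~\ref{lem:interpolation} applies to $Z$ with $A=\{2\}$ and $O=\R^d\setminus\{0\}$. We obtain functions $\varphi_1^+,\dots,\varphi_N^+$ such that the maps $T_{\{2\}}\varphi_l^+$ have no common zero on $Z$. By compactness, they have no common zero on the frames whose two vectors lie in some neighborhood $M'$ of $M$.

Next, apply Lemma~\ref{lem:interpolation} with $k=1$ to the whole sphere $S^{d-1}$ and the coordinates of $g$. We obtain functions $\varphi_1^-,\dots,\varphi_N^-$ whose coefficients $\omega_{\{1\}}$ are so close to $g$ that all their common zeros lie in $M'$.

The map $T_{\{2\}}$ vanishes on odd functions and $T_{\{1\}}$ vanishes on even functions. We may therefore take $\varphi_l^+$ even and $\varphi_l^-$ odd. Then the maps $T_{[2]}(\varphi_l^++\varphi_l^-)$ have no common zero on $V_2(\R^d)$. Lemma~\ref{lem:masses}, with $\varphi_0=0$, gives the masses.
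\end{proof}

\begin{lemma}\label{lem:two-positive}
Let $2\le m\le j-2$. If $\ell(m)\ge j$, then any $j$ masses in $\R^{j+m}$ can be equipartitioned by two hyperplanes.
\end{lemma}

\begin{proof}
Let $d=j+m$. Masses with no equipartition give a normalized $\Gamma$-map
\[
(S^d)^2\longrightarrow U_{\{1\}}^{\oplus j}\oplus L\oplus L^{\oplus(j-1)}
\]
without zeros. Apply Lemma~\ref{lem:stiefel} with $q=j$, $n=m+1$ and $c=2m-j$. Its hypotheses $m-1\ge c+1$ and $j-1\ge c+3$ are both equivalent to $m\le j-2$. We get a $\Gamma$-map $V_2(\R^{m+1})\to L^{\oplus(j-1)}$ without zeros, so $\ell(m)\le j-1$ by \eqref{eq:BFG}.
\end{proof}

The two lemmas combine to give our first theorem.

\thmTwo*

\begin{proof}
An equipartition theorem in $\R^d$ implies the same theorem in higher dimensions, by projection. Let $m_0$ be the least $m$ with $\ell(m)\ge j$. Then $m_0\ge3$, since $\ell(2)=4$.

We first check that $m_0\le j-2$. If $j-1$ is not a power of two, let $2^s$ be the largest power of two not exceeding $j-2$. Then $\ell(2^s)=2^{s+1}\ge j$. If $j=2^t+1$, then $t\ge3$, and $\Delta(j,2)=3\cdot2^{t-1}+2\le2j-3$ by \cite{BFHZ16}. In this case Lemma~\ref{lem:curved}, with $m=j-3$ and $N=j-1$, shows that $\ell(j-3)\ge j$.

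Now Lemma~\ref{lem:two-positive} gives $\Delta(j,2)\le j+m_0$. Lemma~\ref{lem:curved}, with $m=m_0-1$ and $N=j-1$, gives $\Delta(j,2)>j+m_0-1$.

For $j\ge31$, both $\ell(m)$ and $\emb(m)$ are less than $j$ when $m\le15$, and they are equal when $m\ge16$. This gives the second statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
The exact values follow from Theorem~\ref{thm:two} and \eqref{eq:GL}. The embeddings of Mahowald and Milgram \cite{MM} show that $2m-\emb(m)$ is unbounded. For $j=\emb(m)+1\ge6$ we have $\Delta(j,2)\ge j+m+1$, and so $\Delta(j,2)-3j/2>(2m-\emb(m))/2$.
\end{proof}

We close this section with bisections.

\thmBisect*

\begin{proof}
Let $N=\emb(d)=\ell(d)$. By \eqref{eq:Davis}, we have $2d-N=O(\log d)$.

Suppose that some $N$ masses cannot be bisected. Their coefficients $\omega_{\{1,2\}}$ form a $\Gamma$-map $(S^d)^2\to L\oplus L^{\oplus(N-1)}$ without zeros, whose first coordinate is positive on the diagonal. Lemma~\ref{lem:stiefel} with $q=0$ and \eqref{eq:BFG} give $\ell(d)\le N-1$, a contradiction.

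In the other direction, \eqref{eq:BFG} gives a $\Gamma$-map $V_2(\R^{d+1})\to L^{\oplus N}$ without zeros. Apply Theorem~\ref{thm:real} with $A=\{2\}$, $A_0=\emptyset$, $n=d+1$ and $c=2d+2-N$. We obtain functions $\varphi_1,\dots,\varphi_N$ on $\R^{d+1}$ such that the maps $T_{\{2\}}\varphi_l$ have no common zero. As before, we may take them smooth and compactly supported. For small $\varepsilon>0$, push the $N+1$ positive densities $\gamma,\gamma+\varepsilon\varphi_1,\dots,\gamma+\varepsilon\varphi_N$ forward to $\R^d$ by $(x_0,x)\mapsto x/x_0$. For $v_1,v_2\in S^d$ we have
\[
\prod_{i=1}^2\sgn\langle v_i,(1,x/x_0)\rangle=\prod_{i=1}^2\sgn\langle v_i,(x_0,x)\rangle .
\]
So $(v_1,v_2)$ bisects the first mass only if $v_1\perp v_2$, and in that case it fails to bisect one of the others.
\end{proof}

\section{Realizing equivariant maps on Stiefel manifolds}\label{sec:real}

This section contains the proof of the realization theorem.

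\thmReal*

\begin{proof}
Let $X=V_k(\R^n)$ and $E=U_{A_0}\oplus(U_A\otimes\R^N)$, so that $\dim X-\dim E\le c$. A star denotes the component in $U_A\otimes\R^N$. For a subspace $\Xi\subseteq\R^N$, put $E_\Xi=U_{A_0}\oplus(U_A\otimes\Xi)$. Set
\[
R=\rho+(\rho+2)(c+1),\qquad R'=2k(c+2)R .
\]
We take $C'_k$ so large that $N\ge R+c+1$ and that Lemma~\ref{lem:general} applies with this $R'$. Let $\cP$ be the space of functions from that lemma. For $p\in\cP^{N+1}$, consider the polynomial $\Gamma$-map
\[
F_p=(T_{A_0}p_0,T_Ap_1,\dots,T_Ap_N)\colon X\longrightarrow E .
\]
For each $u\in X$, the linear map $p\mapsto F_p(u)$ is onto. We may assume that every $F_p$ has a zero, since otherwise we are done.

Let $\Phi\colon X\to E$ be a $\Gamma$-map without zeros. By approximation and averaging we may take it polynomial. After adding a small generic $F_p$, we may also assume that the tensor $\Phi^*(u)$ has rank $\rho$ outside a semialgebraic set of codimension at least $N-\rho+1\ge c+2$.

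\medskip\noindent\emph{Step 1. A generic test map.}
We claim that for generic $p$, the map $F=F_p$ and the set $K=\{w\in X:F(w)\in\R\Phi(w)\}$ have the following properties.
\begin{enumerate}[(a)]
\item $K$ is a compact invariant submanifold without boundary, of dimension at most $c+1$.
\item $\Phi^*(w)$ has rank $\rho$ for every $w\in K$.
\item The image of $DF_w$ has codimension at most $\rho(c+1)$ in $E$ for every $w\in K$.
\item Let $\Xi\subseteq\R^N$ be a rational subspace of dimension at most $R'$. Then any $k+1$ or fewer frames in $F^{-1}(E_\Xi)$, taken from distinct orbits, have linearly independent spans.
\end{enumerate}
Property (d) is Lemma~\ref{lem:general}. The manifold
\[
\mathcal I=\{(u,t,p)\in X\times\R\times\cP^{N+1}:F_p(u)=t\Phi(u)\}
\]
is an affine bundle over $X\times\R$, of dimension at most $\dim\cP^{N+1}+c+1$. Sard's theorem gives (a), because $\Phi$ has no zeros and so $t$ is determined by $u$. A semialgebraic subset of $\mathcal I$ of codimension at least $c+2$ misses the fiber over a generic $p$. This gives (b). For (c), it is enough to show that the condition fails in codimension at least $c+2$ in the fiber of $\mathcal I$ over each $(u,t)$.

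Since every $F_p$ has a zero, Sard's theorem provides some $F_{p'}$ with a zero at which its derivative is onto. The group $O(n)$ preserves $\cP$ and is transitive on $X$, so we may place this zero at $u$. The fiber of $\mathcal I$ over $(u,t)$ is a product of $N+1$ affine spaces, one for each $p_l$, and it is invariant under adding multiples of $p'$. Hence $D(F_p)_u$ is onto for $p$ in a dense subset of the fiber. Each factor contributes a block of at most $\rho$ rows to $D(F_p)_u$. Suppose that the set where the corank exceeds $\rho(c+1)$ has codimension at most $c+1$. By $(*)$, it contains a point at which the rows of all but $c+1$ blocks are independent. This is a contradiction, and (c) follows.

We fix such an $F$. All its zeros lie in $K$.

\medskip\noindent\emph{Step 2. A small family of subspaces along $K$.}
For $w\in K$, let $\Xi_1(w)\subseteq\R^N$ be the smallest subspace with $\Phi^*(w)\in U_A\otimes\Xi_1(w)$. By (b), it has dimension $\rho$ and depends smoothly on the orbit of $w$. Let $\nu_w$ be the normal space of $K$ at $w$. By (a) and (c), the subspace $DF_w(\nu_w)$ has codimension at most $(\rho+1)(c+1)$ in $E$.

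Let $\Xi_2$ be the span of $(\rho+2)(c+1)$ generic vectors of $\R^N$, and put $\Xi(w)=\Xi_1(w)+\Xi_2$. We claim that for all $w\in K$,
\begin{equation}\label{eq:Xi}
\dim\Xi(w)=R,\qquad F(w)\in E_{\Xi(w)},\qquad DF_w(\nu_w)+E_{\Xi(w)}=E .
\end{equation}
The second condition holds by construction. Since $\dim K\le c+1$, it is enough to show that, for fixed $w$, the other two fail in codimension at least $c+2$. For the first, the codimension is $N-R+1$. For the third, adding a generic vector $\xi$ adds the subspace $U_A\otimes\xi$, which lowers the codimension of the sum by at least one until the sum is $E$. So $(\rho+1)(c+1)$ generic vectors suffice. We have $c+1$ more than that, and $(*)$ gives the claim.

Let $Q$ be the closed $\delta$-neighborhood of $K$ in an invariant metric, with projection $r\colon Q\to K$ and disk fibers $Q_w$. By \eqref{eq:Xi}, the map
\begin{equation}\label{eq:fiber}
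Q_w\xrightarrow{\ F\ }E\longrightarrow E/E_{\Xi(w)}
\end{equation}
vanishes at $w$ and is a submersion there. We fix $\delta$ so small that, for all $w$, the map \eqref{eq:fiber} and its restriction to $\partial Q_w$ are transversal to zero, and the zero set is a disk. These properties persist, by isotopy, if $\Xi(w)$ is replaced by a nearby subspace. The permitted distance is uniform in $w$ by compactness.

\medskip\noindent\emph{Step 3. Passing to finitely many rational subspaces.}
Choose a finite smooth partition of unity $(\chi_\alpha)$ on $K/\Gamma$, with very small supports, such that each point lies in at most $c+2$ supports. For each $\alpha$, choose a rational $R$-dimensional subspace $\Xi_\alpha$ that is very close to $\Xi(w)$ for $w\in\supp\chi_\alpha$. Let $\Pi_\alpha$ be the orthogonal projection onto $\Xi_\alpha$, and set
\[
\Xi'(w)=\Big(\sum_\alpha\chi_\alpha(w)\Pi_\alpha\Big)\Xi(w).
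\]
This is a smooth invariant family of $R$-dimensional subspaces, as close to $\Xi$ as we like. For a set $J$ of indices, write $\Xi_J=\sum_{\alpha\in J}\Xi_\alpha$. Each $\Xi'(w)$ lies in some $\Xi_J$ with $|J|\le c+2$.

Let $E''$ be the bundle over $Q$ with fiber $E_{\Xi'(r(u))}$ at $u$, and let $E'$ be its orthogonal complement in $E$. Write $F=(F',F'')$ and $Y=\{u\in Q:F'(u)=0\}$. By Step~2, the section $F'$ is transversal to zero on $Q$ and on $\partial Q$, and $Y\to K$ is a fiber bundle whose fibers are disks. In particular, the inclusion $Y\subseteq Q$ is a homotopy equivalence.

Let $Y_\alpha=Y\cap r^{-1}(\supp\chi_\alpha)$. Any $k+1$ frames of $Y$ lie in one set $F^{-1}(E_{\Xi_J})$ with $\dim\Xi_J\le(k+1)(c+2)R\le R'$. By (d), a $k$-dimensional subspace of $\R^n$ meets the spans of at most $k$ orbits of $Y$ nontrivially. It therefore meets at most $k(c+2)$ of the closed cones $\bigcup_{u\in Y_\alpha}S(u)\setminus\{0\}$. By compactness of the Grassmannian and of projective space, these cones have open conical neighborhoods $O_\alpha$ such that
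\begin{equation}\label{eq:sparse}
\text{every $k$-dimensional subspace of $\R^n$ meets at most $k(c+2)$ of the $O_\alpha$.}
\end{equation}

\medskip\noindent\emph{Step 4. Removing the zeros by a section of $E''$.}
Let $\beta\ge0$ be an invariant function on $Q$ that vanishes on $\partial Q$ and exceeds $|F|/|\Phi|$ on $K$. A zero of $F+\beta\Phi$ would lie in $K$, so this map has no zeros. Thus $F|_{\partial Q}$ extends over $Q$ without zeros.

Since $\rank E''\ge R\ge c+3$, Lemma~\ref{lem:desuspension} applies to $Q/\Gamma$ and $Y/\Gamma$. It gives an equivariant section $g$ of $E''$ over $Y$, vanishing on $\partial Y$, such that $F''+g$ has no zeros on $Y$. After a cutoff, $g$ vanishes near $\partial Y$. Extend it to an equivariant section of $E''$ supported in the interior of $Q$ and in a small neighborhood of $Y$, and then by zero to $X$. The map $F+g$ has no zeros on $X$: on $Q\setminus Y$ its component $F'$ is nonzero, and outside $Q$ it equals $F$.

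By the definition of $\Xi'$, on $Q$ we can write
\[
g^*(u)=\sum_\alpha g_\alpha(u),\qquad g_\alpha(u)=\chi_\alpha(r(u))\,(\id\otimes\Pi_\alpha)\,y(u),
\]
for a unique $y(u)\in U_A\otimes\Xi(r(u))$. Extended by zero, each $g_\alpha$ is a $\Gamma$-map $X\to U_A\otimes\Xi_\alpha$. If the support of $g$ is close enough to $Y$, then the support of $g_\alpha$ is close to $Y_\alpha$, and so
\begin{equation}\label{eq:support}
g_\alpha(u)\ne0\quad\Longrightarrow\quad S(u)\setminus\{0\}\subseteq O_\alpha .
\end{equation}

\medskip\noindent\emph{Step 5. Replacing $g$ by a test map.}
Consider the compact invariant set
\[
Z=\bigcup_{|J|\le k(c+2)}F^{-1}(E_{\Xi_J}).
\]
By (d) and the choice of $R'$, the spans of two frames in distinct orbits of $Z$ meet only at the origin. So Lemma~\ref{lem:interpolation} applies to $Z$. Choose a basis $(\xi_{\alpha b})_b$ of $\Xi_\alpha$ and write $g_\alpha=\sum_bg_{\alpha b}\otimes\xi_{\alpha b}$. By \eqref{eq:support}, we can approximate $g_{\alpha b}$ uniformly on $Z$ by $T_Af_{\alpha b}$ with $f_{\alpha b}\in\cS(O_\alpha)$. Likewise, we can approximate the $U_{A_0}$-component of $g$ on $Z$ by $T_{A_0}f_0$ with $f_0\in\cS(\R^n\setminus\{0\})$. Put
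\[
G=\Big(T_{A_0}f_0,\ \sum_{\alpha,b}T_Af_{\alpha b}\otimes\xi_{\alpha b}\Big).
\]
If the approximations are close enough, then $F+G$ has no zeros on $Z$.

Now let $u\notin Z$, and let $J$ be the set of those $\alpha$ for which $S(u)$ meets $O_\alpha$. By Lemma~\ref{lem:fourier}(i), we have $T_Af_{\alpha b}(u)=0$ for $\alpha\notin J$. Hence $G(u)\in E_{\Xi_J}$. But $|J|\le k(c+2)$ by \eqref{eq:sparse}, so $F(u)\notin E_{\Xi_J}$. Thus $F+G$ has no zeros on $X$. By linearity of $T_A$ and $T_{A_0}$, it has the required form.
\end{proof}

\section{Lemmas on Walsh coefficients}\label{sec:walsh}

Here we prove the facts about the maps $T_A\varphi$ that were used above. We allow $k\ge1$, and we write $\widehat\varphi(\xi)=\int\varphi(x)e^{-\mathrm i\langle\xi,x\rangle}dx$.

\begin{lemma}\label{lem:fourier}
Let $\varphi$ be a complex Schwartz function, let $u$ be a frame, and let $\emptyset\ne I\subseteq[k]$.
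\begin{enumerate}[(i)]
\item If $\widehat\varphi$ vanishes on $S_I(u)$, then $\omega_I(\varphi;u)=0$.
\item If $\widehat\varphi$ has compact support disjoint from $S_J(u)$ for all $J\subsetneq I$, then
\[
\omega_I(\varphi;u)=\Big(\frac{\mathrm i}{\pi}\Big)^{|I|}\int_{\R^I}\widehat\varphi\Big(\sum_{i\in I}t_iu_i\Big)\prod_{i\in I}\frac{dt_i}{t_i}.
\]
\item Finitely many functionals $\omega_I(\,\cdot\,;u)$, for varying $I$ and $u$, are linearly independent if their subspaces $S_I(u)$ are pairwise distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the marginal of $\varphi$ on $S_I(u)\cong\R^I$. Then $\widehat f$ is the restriction of $\widehat\varphi$, and $\omega_I(\varphi;u)=\int f(s)\prod_i\sgn s_i\,ds$. This gives (i).

In (ii), we have $\widehat f(t)=\widehat h(t)\prod_i(\mathrm it_i)$ for a Schwartz function $h$, so $f=(\prod_i\partial_i)h$. Integration in each variable gives $\omega_I(\varphi;u)=(-2)^{|I|}h(0)$, and the formula follows by Fourier inversion.

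For (iii), consider a nontrivial relation and choose a term with nonzero coefficient whose subspace has maximal dimension. Take a point of that subspace which has all $t_i\ne0$ and lies in no other subspace of the relation. If $\widehat\varphi$ is a small positive bump at this point, then by (i) and (ii) only the chosen term is nonzero.
\end{proof}

The next lemma says that test maps are arbitrary on sets of frames whose spans overlap little.

\begin{lemma}\label{lem:interpolation}
Let $A\subseteq[k]$ and let $Z\subseteq V_k(\R^n)$ be compact and invariant. Assume that for every $u\in Z$ and every $I$ with $|I|\in A$, almost every point of $S_I(u)$ lies in no $S(u')$ with $u'\in Z\setminus\Gamma u$. Let $O$ be an open cone, and let $g\colon Z\to U_A$ be a $\Gamma$-map such that $S(u)\setminus\{0\}\subseteq O$ whenever $g(u)\ne0$. Then $g$ is a uniform limit on $Z$ of maps $T_A\varphi$ with $\varphi\in\cS(O)$.
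\end{lemma}

\begin{proof}
Let $\lambda=(\lambda_I)_{|I|\in A}$ be a tuple of finite signed measures on $Z$ that annihilates all these $T_A\varphi$. By the Hahn--Banach theorem, it is enough to show that $\lambda$ annihilates $g$. All maps involved are equivariant, so by averaging we may assume that $\lambda$ is a $\Gamma$-invariant functional. We show that $\lambda_I$ vanishes on
\[
Z_I=\{u\in Z:S_I(u)\cap O\ne\emptyset\},
\]
by downward induction on $a=|I|$. This suffices, since $g$ vanishes outside each $Z_I$.

Let $W$ be the closed set formed by all $S_J(u)$ with $u\in Z$ and $|J|=a-1$. Take a smooth function $\widehat\varphi$ with compact support in $O\setminus W$. The real and imaginary parts of $\varphi$ lie in $\cS(O)$, so $\lambda$ annihilates $T_A\varphi$. The terms with $|I|<a$ vanish by Lemma~\ref{lem:fourier}(i). The terms with $|I|>a$ vanish by the same statement and the induction hypothesis. The terms with $|I|=a$ are all equal, by symmetry. Fix one such $I$. Lemma~\ref{lem:fourier}(ii) shows that the measure
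\[
d\lambda_I(u)\prod_{i\in I}\frac{dt_i}{t_i}\qquad\text{on }Z\times(\R\setminus\{0\})^I
\]
has zero push-forward to $O\setminus W$ under $\theta(u,t)=\sum_{i\in I}t_iu_i$. The map $\theta$ is proper over the complement of $W$, so this push-forward is well defined.

Let $\Gamma_I\subseteq\Gamma$ be the stabilizer of the set $I$, acting on $u$ and $t$ together. Both $\theta$ and the measure above are $\Gamma_I$-invariant, because a sign change multiplies $\lambda_I$ and $\prod_{i\in I}t_i$ by the same sign. Call $(u,t)$ \emph{simple} if $\theta(u,t)$ lies in no $S(u')$ with $u'\in Z\setminus\Gamma u$. The simple pairs form a Borel set, whose complement is null by hypothesis and Fubini's theorem. If $(u,t)$ is simple, then $\theta(u,t)\notin W$, and the fiber of $\theta$ through $(u,t)$ is its $\Gamma_I$-orbit.

Consequently, every invariant compact set of simple pairs in $\theta^{-1}(O)$ is the full preimage of its image, and has measure zero. By invariance and regularity, the measure vanishes on $\theta^{-1}(O)$. For $u\in Z_I$, the set of $t$ with $\theta(u,t)\in O$ is open and nonempty. Hence $|\lambda_I|(Z_I)=0$.
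\end{proof}

Finally, we show that the frames which solve most of the equations are in general position.

\begin{lemma}\label{lem:general}
Let $k\in A\subseteq[k]$, $\rho=\dim U_A$ and $n\ge k$. There is a finite-dimensional $O(n)$-invariant space $\cP$ of real Schwartz functions with the following properties.
\begin{enumerate}[(i)]
\item For $p\in\cP$, the map $T_Ap$ is polynomial. For each frame $u$, the map $p\mapsto T_Ap(u)$ is onto $U_A$.
\item Let $c,R'\ge0$ satisfy $kn\le\rho N+c$ and $n/\rho>(k+1)(\rho R'+c)+k^2(k+1)^2$. Then the following holds for generic $(p_1,\dots,p_N)\in\cP^N$ and every rational subspace $\Xi\subseteq\R^N$ of dimension at most $R'$. Any $k+1$ or fewer frames $u$, taken from distinct orbits and satisfying $(T_Ap_l(u))_l\in U_A\otimes\Xi$, have linearly independent spans.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cP_D$ consist of the products of $\gamma$ with polynomials of degree at most $D$. A standard Gaussian vector can be written as $\sum_is_iu_i+(\id-\sum_iu_iu_i^{\mathsf T})z$, with independent standard Gaussians $s\in\R^k$ and $z\in\R^n$. This shows that $T_Ap(u)$ is polynomial in $u$ for $p\in\cP_D$.

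Consider $(k+1)$-tuples of frames and a fixed subfamily of their functionals $\omega_I$. The tuples for which this subfamily is dependent on $\cP_D$ form an algebraic set. These sets decrease with $D$, so they stabilize. The union of the $\cP_D$ is dense in $L^1$. So for some $\cP=\cP_D$, the functionals of any $k+1$ frames have the same linear dependences on $\cP$ as on $L^1$. Together with Lemma~\ref{lem:fourier}(iii), this gives (i).

For (ii), let $u^1,\dots,u^r$ be frames from distinct orbits that form a minimal family with dependent spans, where $2\le r\le k+1$. Let $s$ be the dimension of the sum of the spans. Let $P$ be the rank of the functionals $\omega_I(\,\cdot\,;u^a)$ with $|I|\in A$. We claim that
\begin{equation}\label{eq:count}
kP\ge\rho s+1 .
\end{equation}
The first $r-1$ frames have independent spans, so they give $(r-1)\rho$ distinct subspaces $S_I$. Let $b\ge1$ be the dimension of the intersection of $S(u^r)$ with the sum of the other spans, so that $s=rk-b$.

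Suppose that $b<k$. At most $b$ vectors of $u^r$ lie in this intersection. Hence at most $\rho_b=\sum_{a\in A}\binom ba$ of the subspaces $S_I(u^r)$ have occurred before, and $P\ge r\rho-\rho_b$ by Lemma~\ref{lem:fourier}(iii). We have $\binom ba/b\le\binom ka/k$, with strict inequality for $a=k$. So $k\rho_b<b\rho$, which gives \eqref{eq:count}.

Suppose that $b=k$. We must show that $P>(r-1)\rho$. This is clear if $S(u^r)$ has not occurred before. Otherwise $r=2$ by minimality. Since the orbits are distinct, the function $\prod_{i=1}^k\sgn\langle u^2_i,x\rangle$ jumps across a hyperplane that is not one of the $(u_i^1)^\perp$. So it is not a combination of the products of signs defined by $u^1$. This proves \eqref{eq:count}.

For given $r$, $s$ and $P$, these families form a semialgebraic set of dimension at most $sn+k^2(k+1)^2$: we choose an $s$-dimensional subspace and at most $k(k+1)$ vectors in it. For each family, the conditions $(T_Ap_l(u^a))_l\in U_A\otimes\Xi$ define a subspace of $\cP^N$ of codimension at least $P(N-R')$. By \eqref{eq:count} we have $sn\le PN+(Pc-n)/\rho$. Since $P\le(k+1)\rho$,
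\[
P(N-R')-sn-k^2(k+1)^2\ \ge\ \frac n\rho-(k+1)(\rho R'+c)-k^2(k+1)^2\ >\ 0 .
\]
So the exceptional tuples $(p_l)$ form a null set for each $\Xi$, and there are countably many $\Xi$.
\end{proof}

\section{Lemmas on nowhere zero sections}\label{sec:sections}

We use the classical normal bordism obstruction; see Koschorke \cite{Kos}, and Klein and Williams \cite{KW} for a homotopy-theoretic treatment. Let $\eta$ be a real vector bundle of rank $e$ over a compact smooth manifold $Y$, with a nowhere zero section over $\partial Y$. The zero manifold of a transversal extension, with its stable framing, defines a class in the normal bordism group $\Omega_{\dim Y-e}(Y;\eta-TY)$. This class does not depend on the extension. If $\dim Y\le2e-3$, it vanishes if and only if there is a nowhere zero extension.

\begin{lemma}\label{lem:desuspension}
Let $E=E'\oplus E''$ be a vector bundle over a compact smooth manifold $Q$, and let $\sigma=(\sigma',\sigma'')$ be a smooth section with no zeros on $\partial Q$. Assume that $\sigma'$ is transversal to zero on $Q$ and on $\partial Q$, with zero set $Y$. Let $c=\dim Q-\rank E$, and assume that the pair $(Q,Y)$ is $(c+1)$-connected and that $\rank E''\ge c+3$. If $\sigma|_{\partial Q}$ extends to a nowhere zero section of $E$ over $Q$, then $\sigma''|_{\partial Y}$ extends to a nowhere zero section of $E''$ over $Y$.
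\end{lemma}

\begin{proof}
Choose a section $\tau$ of $E''$ that agrees with $\sigma''$ on $\partial Q$ and whose restriction to $Y$ is transversal to zero. Then $(\sigma',\tau)$ is a transversal extension of $\sigma|_{\partial Q}$, with the same zero manifold as $\tau|_Y$. The derivative of $\sigma'$ identifies the normal bundle of $Y$ with $E'$. Hence the map
\[
\Omega_c(Y;E''-TY)\longrightarrow\Omega_c(Q;E-TQ)
\]
induced by the inclusion sends the obstruction on $Y$ to the obstruction on $Q$, which is zero. This map is an isomorphism because $(Q,Y)$ is $(c+1)$-connected. So the obstruction on $Y$ vanishes. Finally, $\dim Y=c+\rank E''\le2\rank E''-3$.
\end{proof}

The last lemma moves a normalized map from the product of spheres to a Stiefel manifold.

\begin{lemma}\label{lem:stiefel}
Let $k\ge2$ and $q\ge0$, and let $E=U_{\{1\}}^{\oplus q}\oplus U_{\{2\}}\oplus E''$ be a representation of $\Gamma$. Put $c=kd-\dim E$ and $n=d+1-q$. Assume that $n>k$, that $\min\{n-k,d-2\}\ge c+1$, and that $\dim E''\ge c+3$. Suppose that $f\colon(S^d)^k\to E$ is a $\Gamma$-map without zeros whose coordinate $\{a,b\}$ in the summand $U_{\{2\}}$ is positive whenever $v_a=v_b$. Then there is a $\Gamma$-map $V_k(\R^n)\to E''$ without zeros.
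\end{lemma}

\begin{proof}
The action on $(S^d)^k$ is free outside the set $\Sigma$ where $v_a=\pm v_b$ for some $a\ne b$. For small $\varepsilon>0$, the set
\[
Q=\Big\{v\in(S^d)^k:\prod_{a<b}\big(1-\langle v_a,v_b\rangle^2\big)\ge\varepsilon\Big\}
\]
is a compact manifold with boundary and a deformation retract of $(S^d)^k\setminus\Sigma$, because a polynomial has finitely many critical values. Since $\Sigma$ is a union of submanifolds of codimension $d$, the space $Q$ is $(d-2)$-connected.

Define a $\Gamma$-map $\sigma'\colon(S^d)^k\to U_{\{1\}}^{\oplus q}\oplus U_{\{2\}}$ by listing the first $q$ coordinates of each $v_a$ and all inner products $\langle v_a,v_b\rangle$ with $a<b$. It is transversal to zero, and its zero set $Y=V_k(\R^n)$ lies in the interior of $Q$. As $Y$ is $(n-k-1)$-connected, the pairs $(Q,Y)$ and $(Q/\Gamma,Y/\Gamma)$ are $(c+1)$-connected.

Let $\sigma=(\sigma',0)$. At each point of $\Sigma$, the maps $f$ and $\sigma$ have a coordinate with the same nonzero sign. So for small $\varepsilon$, the linear homotopy between them has no zeros on $\partial Q$. Since $f$ has no zeros, $\sigma|_{\partial Q}$ extends equivariantly over $Q$ without zeros. Lemma~\ref{lem:desuspension}, applied to $Q/\Gamma$, gives the required map.
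\end{proof}

\end{document}
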